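\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\B}{\mathcal{B}}
\newcommand{\LCob}{\mathcal{LC}ob}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\title[Faithfulness of quantum invariants]{Faithfulness of quantum invariants\\ for bottom tangles in handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using square-summable cocycles on infinite covers, we prove two faithfulness theorems for the category $\B$ of bottom tangles in handlebodies. First, Habiro's functors $J^H$ are jointly faithful when $H$ runs over the finite-dimensional ribbon Hopf algebras. In particular, Reshetikhin--Turaev invariants distinguish all oriented knots. Second, the Kontsevich integral of bottom tangles and the LMO functor are injective on the morphisms with residually nilpotent fundamental group. This proves two conjectures of Habiro and Massuyeau for that class of morphisms. It also shows that a concordance class of string links, or a homology cobordism class of homology cylinders, has at most one member with residually nilpotent group.
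\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

Quantum invariants of knots come in two forms. A ribbon Hopf algebra produces Reshetikhin--Turaev invariants \cite{RT}, and a Drinfeld associator produces the Kontsevich integral. For each form, the basic question is whether the invariants determine the knot.

Both forms extend to functors on the \emph{category $\B$ of bottom tangles in handlebodies} \cite{Hab}. A morphism $T:m\to n$ of $\B$ is a framed tangle with $n$ arcs in the standard handlebody of genus $m$. Taking its exterior $E_T$ embeds $\B$ into the category $\LCob$ of Lagrangian cobordisms. Habiro \cite{Hab} associated to each ribbon Hopf algebra $H$ a braided monoidal functor
$$
J^H:\B\longrightarrow \mathbf{Mod}_H .
$$
Habiro and Massuyeau \cite{HM} extended the Kontsevich integral to a functor $Z^\B$, and they showed that $Z^\B(T)$ determines the value $\tZ(E_T)$ of the LMO functor of \cite{CHM}. They conjectured that $Z^\B$ is faithful \cite[Conjecture 1.4]{HM}, and that $\tZ$ is faithful on all of $\LCob$ \cite[\S 1.7]{HM}.

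In the present paper, we solve the faithfulness problem for the functors $J^H$ completely, and we solve it for $Z^\B$ and $\tZ$ under a hypothesis on fundamental groups.

\subsection{Faithfulness of the functors $J^H$}

Let $D(Q)$ denote the Drinfeld double of a finite group $Q$. It is a finite-dimensional ribbon Hopf algebra.

\begin{theorem}[see Section \ref{sec:end}]\label{thmA}
Let $T,T':m\to n$ in $\B$. If $J^{D(Q)}(T)=J^{D(Q)}(T')$ for every finite group $Q$, then $T=T'$. Moreover, the functors $J^{D(Q)}$ are jointly faithful on the linearization $\C\B$ of $\B$.
\end{theorem}

\begin{cor}\label{corA}
Two oriented knots in $S^3$ are isotopic if they have the same Reshetikhin--Turaev invariants for all simple modules over all the $D(Q)$.
\end{cor}

Equivalently, the colouring polynomials of Eisermann \cite{Eis} form a complete invariant of oriented knots. For closed $3$-manifolds the analogous statement is false, by the examples of Funar \cite{Fun}.

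\subsection{Faithfulness of $Z^\B$ and $\tZ$ in the residually nilpotent case}

We call a cobordism \emph{residually nilpotent} if the lower central series of its fundamental group has trivial intersection. We apply the same term to a tangle with such an exterior.

\begin{theorem}[see Theorem \ref{thm:nilp}]\label{thmB}
Let $X,Y:m\to n$ be residually nilpotent Lagrangian cobordisms. If $\tZ(X)=\tZ(Y)$, then $X=Y$. Consequently, $Z^\B$ is a complete invariant of residually nilpotent bottom tangles in handlebodies.
\end{theorem}

The proof uses only the Milnor invariants contained in $\tZ$. Hence it has a four-dimensional consequence.

\begin{cor}\label{corB}
A concordance class of string links contains at most one residually nilpotent string link. A homology cobordism class of homology cylinders contains at most one residually nilpotent homology cylinder.
\end{cor}

This may be compared with Gordon's use of residual nilpotence for ribbon concordances of knots \cite{Gor}. Here no ribbon hypothesis is made.

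We do \emph{not} prove the conjectures of Habiro and Massuyeau in general. A non-trivial knot is never residually nilpotent, so Theorem \ref{thmB} does not decide whether Vassiliev invariants distinguish knots. See Example \ref{ex} for cobordisms to which it applies.

\subsection{Relationship with profinite rigidity}

Both theorems recover a $3$-manifold from a completion of its fundamental group, marked by the boundary. The completion is profinite in Theorem \ref{thmA} and pro-$p$ in Theorem \ref{thmB}.

Profinite completions of $3$-manifold groups have been much studied. They detect the figure-eight knot \cite{BF,BR}, they distinguish graph knot groups \cite{Wil}, and they determine the JSJ decomposition \cite{WZ3}. Liu \cite{Liu} proved that they determine a finite-volume hyperbolic $3$-manifold up to finitely many possibilities, and Xu \cite{Xu} studied their effect on cusps. We are also aware of a recent announcement by Xu of profinite rigidity among lattices in $\mathrm{PSL}_2(\C)$, which we have not been able to consult. It may contain Theorem \ref{thm:cusp}, the hyperbolic step in the proof of Theorem \ref{thmA}. We therefore claim no priority for that step, and we prove it independently. Theorem \ref{thmB} is of a different nature, since all the pro-$p$ groups occurring in it are free.

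Our method is as follows. Suppose that $X$ and $Y$ have the same boundary and the same marked completion. In each finite cover, the same boundary cocycles then extend over $X$ and over $Y$. By L\"uck approximation, this persists for square-summable cocycles on an infinite cover. Stokes' formula on \emph{one component} of the cover of $Y$ gives an identity for the cocycles of $X$. We test this identity on explicit cocycles coming from hyperbolic geometry, and find that the component contains the whole fundamental group of $X$.

\subsection{Organization of the paper}

In Section \ref{sec:bordered}, we relate $J^H$ and $\tZ$ to completions of fundamental groups. In Section \ref{sec:approx}, we prove the identity just mentioned. We deduce Theorem \ref{thmB} in Section \ref{sec:nilp}. In Section \ref{sec:cusp}, we apply the same identity to cusps, and in Section \ref{sec:JH} we prove Theorem \ref{thmA}. Section \ref{sec:persp} indicates what remains open.

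\subsection{Conventions}

The ground field is $\C$. When $Z^\B$ or $\tZ$ is applied, parenthesizations of the source and the target are fixed. Apart from covers, $3$-manifolds are compact, connected and oriented. We use geometrization freely, together with the residual finiteness of $3$-manifold groups \cite{Hem2}. The profinite completion of a group $G$ is denoted by $\wh G$, and the closure in $\wh G$ of a subgroup $P$ by $\ol P$.

\section{Bordered manifolds and their completions}\label{sec:bordered}

In this section, we translate the hypotheses of Theorems \ref{thmA} and \ref{thmB} into group theory.

\subsection{Bordered manifolds}

Let $\Sigma$ be a closed, connected, oriented, pointed surface, and set $\pi=\pi_1(\Sigma)$. A \emph{bordered manifold} is a $3$-manifold $X$ with $\partial X=\Sigma$. Two bordered manifolds are \emph{isomorphic} if the identity of $\Sigma$ extends to a homeomorphism between them. Thus a morphism $m\to n$ in $\LCob$ is an isomorphism class of bordered manifolds, with $\Sigma$ of genus $m+n$. A bottom tangle $T$ is determined by the bordered manifold $E_T$ \cite[\S 2.4]{HM}.

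Set $G_X=\pi_1(X)$. A homomorphism is said to be \emph{under $\pi$} if it commutes with the maps from $\pi$. For a finite group $Q$ and a homomorphism $\sigma:\pi\to Q$, let
$$
n_X(Q,\sigma)=\#\{\text{homomorphisms } G_X\to Q \text{ extending } \sigma\}.
$$
These are the Dijkgraaf--Witten invariants of $X$ \cite{DW}.

\begin{lemma}\label{lem:count}
If $n_X=n_Y$, then there is an isomorphism $\wh G_X\to\wh G_Y$ under $\pi$.
\end{lemma}

\begin{proof}
By induction on $|Q|$, the numbers of \emph{surjective} extensions of $\sigma$ agree for $X$ and $Y$. Let $G_X(k)$ be the quotient of $G_X$ by the intersection of its normal subgroups of index at most $k$. Then there is a surjection $G_Y\to G_X(k)$ under $\pi$, and it factors through $G_Y(k)$. By symmetry, the resulting map $G_Y(k)\to G_X(k)$ is an isomorphism. As $k$ varies, these isomorphisms form an inverse system of non-empty finite sets. Its limit is non-empty.
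\end{proof}

\subsection{The functors $J^{D(Q)}$}

\begin{lemma}\label{lem:double}
For $T:m\to n$ in $\B$, the number $n_{E_T}(Q,\sigma)$ is a linear function of $J^{D(Q)}(T)$, this function being independent of $T$.
\end{lemma}

\begin{proof}
The algebra $D(Q)$ has a basis $\{\delta_xy\mid x,y\in Q\}$, where the $\delta_x$ are orthogonal idempotents and $y\delta_xy^{-1}=\delta_{yxy^{-1}}$. Its $R$-matrix is $\sum_x\delta_x\otimes x$ and its pivotal element is $1$.

Suppose that $m=0$. Then $J^{D(Q)}(T)\in D(Q)^{\otimes n}$ is the universal invariant, obtained by placing $R^{\pm1}$ at the crossings and multiplying along the components. The non-zero terms correspond to the labelings of a diagram that satisfy the Wirtinger relations. Hence
$$
J^{D(Q)}(T)=\sum_{\rho:\,\pi_1(E_T)\to Q}\ \bigotimes_{i=1}^n\delta_{\rho(\mu_i)}\,\rho(\lambda_i),
$$
where $\mu_i,\lambda_i$ are suitably based and oriented meridians and longitudes. These elements generate $\pi$, so $n_{E_T}(Q,\sigma)$ is a coefficient of this tensor.

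In general, let $c_m:0\to 2m$ consist of the cores of the standard handlebody of genus $m$ in $S^3$ and of the complementary handlebody. Its exterior is a thickened once-punctured surface. Therefore the exterior of $(T\otimes\mathrm{id}_m)\circ c_m$ is $E_T$, with a change of boundary parametrization that does not depend on $T$. Since $J^{D(Q)}$ is a monoidal functor, we are reduced to the case $m=0$.
\end{proof}

\subsection{The LMO functor}

\begin{lemma}\label{lem:LMO}
Let $X,Y:m\to n$ in $\LCob$, and let $p$ be a prime. Assume that $\tZ(X)=\tZ(Y)$, or that $X$ and $Y$ are homology cobordant relative to the boundary. Then the pro-$p$ completions of $G_X$ and $G_Y$ are isomorphic under $\pi$.
\end{lemma}

\begin{proof}
In the second case this is Stallings' theorem \cite{Sta}. Consider the first case. By \cite{CHM}, $X$ is the exterior of a framed tangle with $m+n$ arcs in a homology cube, and $\tZ(X)$ is the Kontsevich--LMO invariant of this tangle up to an invertible normalization. The tree part of the latter determines all the Milnor invariants of the tangle \cite{HaMa,Mof}; see also \cite{Mas}.

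By Stallings' theorem, the meridians freely generate the pro-$p$ completion of $G_X$. The Milnor invariants are the coefficients of the Magnus expansions of the longitudes, so they determine the map from $\pi$ to this free pro-$p$ group. The same holds for $Y$.
\end{proof}

\section{Square-summable cocycles}\label{sec:approx}

In this section, we prove the identity on which both theorems rest.

\subsection{Setting}\label{sec:setting}

Let $X$ and $Y$ be triangulated $3$-manifolds with a common boundary component $S$, containing the base point. Set $D=X\cup_SY$. We assume that the following data are given.

\begin{itemize}
\item[(a)] A profinite group $\G$, identified with the profinite completions of both $G_X$ and $G_Y$, or with the pro-$p$ completions of both. The two maps $\pi_1(S)\to\G$ agree. The closures of the groups of the other boundary components are the same for $X$ and $Y$, up to conjugacy. In particular, we have a map $\pi_1(D)\to\G$.
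\item[(b)] A continuous representation $V_E$ of $\G$, of finite dimension over a finite extension $E$ of $\Q_p$, with an invariant symmetric bilinear form. For each component of $\partial D$, the subspace fixed by its fundamental group is isotropic.
\item[(c)] A field embedding $E\to\C$, and a profinite quotient $\Gamma$ of $\G$.
\end{itemize}

Then $V=V_E\otimes_E\C$ is a local system on $D$. The fixed subspaces form an isotropic subsystem $V_0$ over $\partial D$.

Let $\Lambda,\Lambda_X,\Lambda_Y\subset\Gamma$ be the images of $\pi_1(D),G_X,G_Y$, regarded as discrete groups. Let $Q$ be either $\Lambda$ or a finite continuous quotient of $\Gamma$. We denote by $D_Q$ the corresponding regular cover of $D$, and by $X_Q,Y_Q,S_Q$ the preimages of $X,Y,S$. The fiber over the base point is $Q$. Monodromy acts on it from the left, and deck transformations act from the right.

The spaces $X_\Lambda$ and $Y_\Lambda$ need not be connected. Let $Y_0$ be the component of $Y_\Lambda$ containing $1\in\Lambda$, and set $S_0=S_\Lambda\cap Y_0$. For $x\in\Lambda$ we have
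\begin{equation}\label{eq:member}
x\in S_0\quad\Longleftrightarrow\quad x\in\Lambda_Y .
\end{equation}

A simplicial $1$-cocycle with coefficients in $V$, on one of these covers, is \emph{admissible} if its values on the edges over $\partial D$ lie in $V_0$. Norms of cochains are measured with Hermitian metrics pulled back from $D$. Cup products are formed with the bilinear form and an ordering of the vertices of $D$.

\subsection{Finite covers}

For $W=X,Y,D$ and finite $Q$, let $L_W(Q)$ be the space of restrictions to $S_Q$ of admissible cocycles on $W_Q$.

\begin{lemma}\label{lem:finite}
We have $L_X(Q)=L_Y(Q)=L_D(Q)$.
\end{lemma}

\begin{proof}
Since $L_D(Q)=L_X(Q)\cap L_Y(Q)$, it suffices to prove the first equality. We may work over $E$. Write $V_E[Q]$ for the module of functions $Q\to V_E$.

The space $L_X(Q)$ contains all coboundaries. Its image in $H^1(\pi_1(S);V_E[Q])$ consists of the restrictions of those crossed homomorphisms $\xi:G_X\to V_E[Q]$ that become principal, modulo $V_0$, on the group of each of the other boundary components.

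Since $G_X$ is finitely generated, every crossed homomorphism takes values in a $\G$-invariant $\Z_p$-lattice $L$. It defines a homomorphism $G_X\to L\rtimes\G$. The target is profinite, and it is pro-$p$ if $\G$ is. Hence $\xi$ extends continuously to $\G$. By continuity, the condition on a boundary subgroup is equivalent to the same condition on its closure. Thus the image of $L_X(Q)$ in cohomology is expressed in terms of the data (a) and (b), which are the same for $X$ and $Y$.
\end{proof}

\subsection{The infinite cover}

We use the following approximation theorem. Let $\Lambda$ be a finitely generated group, and let $Q_i$ be finite quotients of $\Lambda$ whose kernels decrease and have trivial intersection. For a matrix $A$ over $\C[\Lambda]$, we have
\begin{equation}\label{eq:luck}
\dim_\Lambda\ker\big(A\text{ on }\ell^2(\Lambda)^d\big)=\lim_{i\to\infty}\frac{1}{|Q_i|}\dim_\C\ker\big(A\text{ on }\C[Q_i]^d\big),
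\end{equation}
where $\dim_\Lambda$ is the von Neumann dimension. This is due to L\"uck \cite{Luc} for rational coefficients, and to Jaikin-Zapirain \cite{Jai} for complex coefficients.

\begin{proposition}\label{prop:key}
If $a$ and $b$ are square-summable admissible cocycles on $X_\Lambda$, then
$$
\langle a\cup b,S_0\rangle=0 .
$$
Here the left-hand side is the absolutely convergent sum of $a\cup b$ over the oriented triangles of $S_0$.
\end{proposition}

\begin{proof}
For $W=X,D$, let $Z_W$ be the Hilbert $\Lambda$-module of square-summable admissible cocycles on $W_\Lambda$. Let $Z_W^0$ be the kernel of restriction to $S_\Lambda$, and let $L_W$ be the closure of its image. Then
$$
\dim_\Lambda L_W=\dim_\Lambda Z_W-\dim_\Lambda Z^0_W .
$$
Both $Z_W$ and $Z_W^0$ are kernels of finite matrices over $\C[\Lambda]$. Since $\Lambda$ is a countable dense subgroup of $\Gamma$, we can apply \eqref{eq:luck} with finite continuous quotients $Q_i$ of $\Gamma$. We obtain
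$$
\dim_\Lambda L_W=\lim_{i\to\infty}\dim_\C L_W(Q_i)/|Q_i| .
$$
By Lemma \ref{lem:finite}, the closed submodules $L_D\subset L_X$ have the same dimension. Hence they are equal.

Thus, on $S_\Lambda$, the cocycles $a$ and $b$ are $\ell^2$-limits of restrictions of elements of $Z_D$. The pairing in the statement is continuous for the $\ell^2$-norm, so we may assume that $a,b\in Z_D$. Then $a\cup b$ is a summable $2$-cocycle on $Y_0$. We sum its coboundary over the tetrahedra of $Y_0$. The interior triangles cancel in pairs, and the triangles over $\partial D$ contribute $0$ because $V_0$ is isotropic. What remains is $\pm\langle a\cup b,S_0\rangle$.
\end{proof}

\section{The LMO functor on residually nilpotent cobordisms}\label{sec:nilp}

In this section, we apply Proposition \ref{prop:key} with trivial coefficients.

\subsection{Recovering the group from its pro-$p$ completion}

\begin{theorem}\label{thm:contain}
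Let $X,Y$ be bordered manifolds, with $\Sigma$ of genus at least $2$. Assume that the pro-$p$ completions of $G_X$ and $G_Y$ are identified under $\pi$ with a group $\G$. Assume that $X$ is irreducible, that $G_X$ contains no $\Z^2$, and that $G_X\to\G$ is injective. Then the image of $G_X$ in $\G$ is contained in the image of $G_Y$.
\end{theorem}

\begin{proof}
We use the setting of Section \ref{sec:setting}, with $S=\Sigma$, $V=\C$ and $\Gamma=\G$. By Thurston's hyperbolization theorem (see \cite{Kap}), we have
$$
X=(\HH^3\cup\Omega)/G_X ,
$$
where $G_X$ acts by M\"obius transformations on the unit ball $\HH^3\subset\R^3$, and $\Omega\subset S^2$ is its domain of discontinuity. We choose the triangulation of $X$ to be smooth. Since $G_X\to\G$ is injective, the component of $X_\Lambda$ containing $1$ is $\HH^3\cup\Omega$. Set $U=\Omega\cap S_0$. This is a non-empty union of components of $\Omega$. By \eqref{eq:member}, it suffices to show that $U=\Omega$.

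Let $K\subset\HH^3\cup\Omega$ be a compact set containing a lift of each simplex. For $g\in G_X$, let $\lambda_g$ be the maximum on $K$ of the Euclidean dilation factor $|g'|$. The points $g^{-1}(\infty)$ lie outside the closed ball and accumulate only on the limit set, so they stay away from $K$. Hence $|g'|\ge\lambda_g/C$ on $K$, with $C$ independent of $g$. A small disk in $K\cap\Omega$ has pairwise disjoint translates, of finite total area. Therefore
\begin{equation}\label{eq:sum2}
\sum_{g\in G_X}\lambda_g^2<\infty .
\end{equation}

Let $u,v$ be smooth functions on $\R^3$. Let $a,b$ be the coboundaries of their restrictions to the vertices of $\HH^3\cup\Omega$, extended by zero to $X_\Lambda$. By \eqref{eq:sum2}, these cocycles are square-summable. Let $u_0,v_0$ be the functions that agree with $u,v$ at the vertices and are affine in the barycentric coordinates of each simplex. The value of $a\cup b-b\cup a$ on a triangle is twice the integral of $du_0\wedge dv_0$. So Proposition \ref{prop:key} gives $\int_Udu_0\wedge dv_0=0$.

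Next, we have
$$
du\wedge dv-du_0\wedge dv_0=d\theta,\qquad\text{where }\theta=(u-u_0)\,dv-(v-v_0)\,du_0 .
$$
The integral of $\theta$ along an edge is well defined, and it is $O(\lambda_g^2)$ for an edge in $gK$. We apply Stokes' formula to each triangle of $U$. By \eqref{eq:sum2} the edge terms are absolutely summable, and they cancel in pairs. Hence
$$
\int_Udu\wedge dv=0 .
$$

Every $2$-form on $S^2$ of total integral zero is a finite sum of forms $du\wedge dv$, so its integral over $U$ vanishes. If $\Omega\setminus U$ were non-empty, it would be open. The difference of two bump forms of integral $1$, supported in $U$ and in $\Omega\setminus U$, would then give a contradiction. Thus $U=\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

By Lemma \ref{lem:LMO}, the next result implies the first assertion of Theorem \ref{thmB}. The second assertion follows because $Z^\B(T)$ determines $\tZ(E_T)$ \cite[Theorem 1.5]{HM}. Corollary \ref{corB} follows as well, since homology cylinders and exteriors of string links embed in homology spheres.

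\begin{theorem}\label{thm:nilp}
Let $X,Y$ be residually nilpotent bordered manifolds, each of which embeds in an integral homology sphere. If the pro-$p$ completions of $G_X$ and $G_Y$ are isomorphic under $\pi$ for some prime $p$, then $X$ and $Y$ are isomorphic.
\end{theorem}

\begin{proof}
A residually nilpotent group with cyclic abelianization is cyclic. A sphere or a torus in the interior of $X$ bounds a submanifold $N$ disjoint from $\Sigma$, with $H_1(N)=0$ or $H_1(N)=\Z$ respectively. For a sphere, $\pi_1(N)$ embeds in $G_X$, so it is trivial and $N$ is a ball. For an incompressible torus, $\pi_1(N)$ would embed in $G_X$, so it would be a cyclic group containing $\Z^2$. Thus $X$ is irreducible and contains no incompressible torus. The same holds for $Y$.

If $\Sigma$ has genus $0$, then $X$ and $Y$ are balls. If it has genus $1$, they are solid tori with the same meridian. Assume that the genus is at least $2$. By the torus theorem \cite{JS}, neither group contains $\Z^2$.

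The group $H_1(X)$ is free abelian and $H_2(X)=0$. By Stallings' theorem, the lower central quotients $G_X/\gamma_kG_X$ are free nilpotent, hence residually $p$. So $G_X$ embeds in its pro-$p$ completion, and so does $G_Y$. Applying Theorem \ref{thm:contain} in both directions, we obtain an isomorphism $G_X\to G_Y$ under $\pi$.

Since $X$ and $Y$ are aspherical, the identity of $\Sigma$ extends to a homotopy equivalence $X\to Y$. By Waldhausen's theorem \cite{Wal}, in the form of \cite[Theorem 13.6]{Hem1}, it is homotopic relative to $\Sigma$ to a homeomorphism.
\end{proof}

\begin{example}\label{ex}
(1) Every cobordism whose underlying manifold is a handlebody is residually nilpotent. Further examples arise by gluing a solid torus along an annulus in the boundary, so as to adjoin a root of an element that is not a proper power. If one starts from a residually nilpotent homology handlebody and obtains a homology handlebody, then the result is residually nilpotent \cite{JM}. This operation can be iterated.

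(2) Suppose that a faithful representation $G_X\to\mathrm{SL}_2(\C)$, for instance a hyperbolic holonomy, lies on an irreducible component of the representation variety that contains the trivial representation. Let $(A,\mathfrak m)$ be the local ring of this component at the trivial representation. The tautological map $G_X\to\mathrm{SL}_2(A)$ is injective and trivial modulo $\mathfrak m$. Since $\bigcap_k\mathfrak m^k=0$, the manifold $X$ is residually nilpotent.
\end{example}

\section{Hyperbolic manifolds with a marked cusp}\label{sec:cusp}

In this section, we treat the case where the marked surface is a torus. Let $M,M'$ be $3$-manifolds with finite-volume hyperbolic interiors. Let $G,G'$ be their groups, with cusp subgroups $P_0,\dots,P_r$ and $P'_0,\dots,P'_r$.

\begin{theorem}\label{thm:cusp}
Let $\Phi:\wh G\to\wh G'$ be an isomorphism such that $\Phi(P_0)=P_0'$, and such that $\Phi(\ol{P_j})$ is conjugate to $\ol{P'_j}$ for each $j$. Then $\Phi$ is conjugate, by an element of $\wh G'$, to the completion of an isomorphism $G\to G'$.
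\end{theorem}

\subsection{Review of Dehn fillings}

Infinite covers of a torus have no reduced $\ell^2$-cohomology, so we first make the cusp groups finite. In this section, $n$ runs over the numbers $\operatorname{lcm}(1,\dots,i)$. Set
$$
G_n=G/\langle\!\langle nP_0,\dots,nP_r\rangle\!\rangle ,
$$
and define $G'_n$ similarly. Each finite quotient of $G$ factors through $G_n$ for large $n$. We need two known results.

\begin{itemize}
\item[(D1)] For large $n$, the groups $P_j/nP_j$ embed in $G_n$ \cite{GM,Osi}, their conjugates are the maximal finite subgroups of $G_n$ (see \cite{FM,DG}), and $G_n$ is residually finite \cite{Wis}.
\item[(D2)] Suppose that, for infinitely many $n$, we are given an isomorphism $\phi_n:G_n\to G'_n$ matching the conjugacy classes of the images of the cusp subgroups. Then there is an isomorphism $G\to G'$ that induces $\phi_n$, up to an inner automorphism, for infinitely many $n$.
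\end{itemize}

Statement (D2) is the rigidity theorem of Dahmani and Guirardel \cite{DG}. It applies because $G$ and $G'$ have no splitting over an elementary subgroup relative to their cusp subgroups.

\subsection{An Eisenstein cocycle}

The following construction is a version of the classical Eisenstein classes; compare \cite{Sul,Har}. Regard $G$ as a subgroup of $\mathrm{PSL}_2(\C)$ with entries in a number field, such that $P:=P_0$ fixes $\infty$. A matrix $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ acts on rational functions by
$$
(gf)(z)=(a-cz)^4\,f\Big(\frac{dz-b}{a-cz}\Big).
$$
Let $V$ be the submodule of polynomials of degree at most $4$. It has an invariant non-degenerate symmetric form. Pairing with the constant $1$ extracts the coefficient of $z^4$, up to a non-zero factor. The constants are the only vectors fixed by a lattice of translations, and they form an isotropic line.

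For a non-zero column vector $v=(a,c)\in\C^2$, set
$$
F_v(z)=\frac{(\bar az+\bar c)^5}{|v|^{10}\,(a-cz)} .
$$
We have $F_{-v}=F_v$ and $F_{e_1}=z^5$, where $e_1=(1,0)$. Modulo $V$,
\begin{equation}\label{eq:polar}
F_v\equiv-\frac{c^{-6}}{z-a/c}\quad\text{if }c\ne0,\qquad\qquad F_v\equiv a^{-6}z^5\quad\text{if }c=0 .
\end{equation}
The function $gF_{e_1}=(dz-b)^5/(a-cz)$ is congruent to $F_{ge_1}$ by \eqref{eq:polar}, and it is equal to $F_{ge_1}$ if $g$ is unitary. It follows that $gF_v\equiv F_{gv}$ for all $g$ and $v$, with equality if $g$ is unitary.

Let $\CC=\{\pm ge_1\mid g\in G\}\cong G/P$. In the ball model, the elements $v\in\CC$ correspond to disjoint horoballs, of Euclidean diameters comparable to $|v|^{-2}$. Adding up their volumes, we get
\begin{equation}\label{eq:sum6}
\sum_{v\in\CC}|v|^{-6}<\infty .
\end{equation}
Each $P$-orbit in $\CC\setminus\{\pm e_1\}$ has a representative with $a/c$ in a fixed parallelogram. So the sum of $|c|^{-6}$ over these orbits converges too.

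For $\gamma\in G$ and $v\in\CC$, set
$$
\xi(\gamma)(v)=\gamma F_{\gamma^{-1}v}-F_v\ \in V .
$$
This expression is continuous in $v\in\C^2\setminus\{0\}$ and homogeneous of degree $-6$. By \eqref{eq:sum6}, $\xi$ is a crossed homomorphism $G\to\ell^1(\CC;V)$.

Now let $n$ be large. For $x\in G_n$, let $\CC_x$ be the set of the $\pm ge_1$ such that $g$ maps to $x$. Each element of $\CC$ lies in $n^2$ of these sets. Hence
$$
\xi_n(\gamma)(x)=\sum_{v\in\CC_x}\xi(\gamma)(v)
$$
defines a crossed homomorphism $G\to\ell^1(G_n;V)$. Its class is represented by a summable simplicial cocycle $a_n$, with coefficients in $V$, on the $G_n$-cover of $M$. The boundary components of this cover are tori, with groups $nP_j$.

We write translations as complex numbers $\omega$. Let $\alpha,\eta\in H^1(nP;V)$ be the classes of
$$
\omega\longmapsto(z-\omega)^5-z^5\qquad\text{and}\qquad\omega\longmapsto\eta(\omega):=\zeta(z+\omega)-\zeta(z),
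$$
where $\zeta$ is the Weierstrass zeta function of the lattice $nP$. Then
\begin{equation}\label{eq:cup}
\eta\cup\eta=0,\qquad\alpha\cup\eta\neq0 .
\end{equation}
Indeed, $\eta$ takes values in the isotropic line of constants. Moreover, the coefficient of $z^4$ in $(z-\omega)^5-z^5$ is $-5\omega$. So $\alpha\cup\eta$ is a non-zero multiple of $\omega_1\eta(\omega_2)-\omega_2\eta(\omega_1)$, for a basis $\omega_1,\omega_2$ of $nP$. This equals $\pm2\pi i$ by Legendre's relation.

\begin{lemma}\label{lem:eis}
On the boundary torus over the cusp $P_0$ that contains $x\in G_n$, the class of $a_n$ is
$$
\epsilon(x)\,\alpha+\varphi_n(x)\,\eta .
$$
Here $\epsilon$ is the characteristic function of $P/nP$, and $\varphi_n(x)$ is the sum of $c^{-6}$ over the $nP$-orbits in $\CC_x\setminus\{\pm e_1\}$. On each torus over another cusp, the class of $a_n$ comes from the fixed line of the cusp group.
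\end{lemma}

\begin{proof}
Consider a torus over the cusp $P_j$. After a unitary change of coordinates, $P_j$ fixes $\infty$. The class in question is that of $\gamma\mapsto\xi_n(\gamma)(x)$ on $nP_j$. It is the absolutely convergent sum of the contributions of the $nP_j$-orbits $O\subset\CC_x$.

A vector with $c=0$ occurs only when $j=0$ and $x\in P/nP$. It is then $\pm e_1$, and it contributes $\alpha$.

On any other orbit $O$, the number $c^{-6}$ is constant, and the poles $z_v=a/c$ form a coset of the lattice. For $v\in O$ we have
$$
|F_v(z)|\le \frac{C\,(1+|z|)^5}{(1+|z_v|)^{5}\,|z-z_v|},
$$
with $C$ depending only on $O$. Hence $F_O=\sum_{v\in O}F_v$ is meromorphic on $\C$, and it is $O(|z|^4)$ at infinity away from its poles. Let $\zeta$ be the zeta function of $nP_j$, and fix $v\in O$. By \eqref{eq:polar}, the function $F_O(z)+c^{-6}\zeta(z-z_v)$ is entire. By the growth estimate, it belongs to $V$. The contribution of $O$ is $\gamma\mapsto\gamma F_O-F_O$. It is therefore cohomologous to $c^{-6}$ times the quasi-period homomorphism of $\zeta$, which takes values in the constants.
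\end{proof}

\begin{lemma}\label{lem:nonzero}
Let $h\in G\setminus P$. For large $n$, the image of $h$ in $G_n$ is not in $P/nP$, and $\varphi_n(h)\neq0$.
\end{lemma}

\begin{proof}
Let $c(g)$ denote the lower left entry of $g$. The function $c(g)^2$ depends only on the double coset $PgP$, and it vanishes exactly on $P$. It is a coefficient of the adjoint representation, which is defined over a finitely generated ring. We reduce this representation modulo maximal ideals. It follows that two double cosets with different values of $c^2$ have different images in $G_n$ for large $n$. This proves the first assertion.

Let $I_n$ be the set of double cosets $PgP$ having the same image in $G_n$ as $PhP$. Each of them contributes the same number $k_n\geq1$ of $nP$-orbits to $\CC_h$, namely the order of the stabilizer in $P/nP$ of the coset $h(P/nP)$. Thus
$$
\varphi_n(h)=k_n\sum_{PgP\in I_n}c(g)^{-6}.
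$$
The sets $I_n$ decrease and contain $PhP$. On their intersection we have $c(g)^2=c(h)^2$. By dominated convergence, the last sum tends to a positive integer multiple of $c(h)^{-6}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cusp}}

The isomorphism $\Phi$ induces isomorphisms $\wh G_n\cong\wh G'_n$. We use the setting of Section \ref{sec:setting} with $X=M$, $Y=M'$, $\G=\wh G$ and $\Gamma=\wh G_n$. The surface $S$ is the torus of $P_0$, identified with that of $P'_0$ by means of $\Phi$.

The representation $V$ is defined over a number field. Choose a prime of that field at which $V$ is integral, and let $E$ be the completion. Then $V_E$ extends continuously to $\wh G$. Choose an embedding $E\to\C$ that extends the inclusion of the number field. The resulting local system on $M$ is $V$. By (D1), for large $n$ we have $\Lambda_X=G_n$ and $\Lambda_Y=G'_n$.

We extend $a_n$ by zero to $X_\Lambda$. The tori over a given cusp are isomorphic finite complexes. So, by Lemma \ref{lem:eis}, we can make $a_n$ admissible by adding the coboundary of a summable $0$-cochain. In particular, $a_n$ is square-summable.

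Let $h\in G\setminus P$. Let $b_n$ be the translate of $a_n$ by the deck transformation $x\mapsto xh$. On the component of $S_\Lambda$ containing $x\in G_n$, the classes of $a_n$ and $b_n$ are
$$
\epsilon(x)\alpha+\varphi_n(x)\eta\qquad\text{and}\qquad\epsilon(xh^{-1})\alpha+\varphi_n(xh^{-1})\eta .
$$
By \eqref{eq:cup}, $a_n\cup b_n$ integrates to zero on all components except the two containing $1$ and $h$. By Lemma \ref{lem:nonzero}, for large $n$ these two are distinct, and the integral on the first is $\varphi_n(h^{-1})\,\alpha\cup\eta\neq0$. The first lies in $S_0$. By Proposition \ref{prop:key}, the second lies in $S_0$ too. By \eqref{eq:member}, we have $h\in\Lambda_Y$.

We apply this to a finite generating set of $G$, noting that $P$ maps into $\Lambda_Y$. We obtain $G_n\subset G'_n$ for large $n$. Exchanging $M$ and $M'$, we see that $\Phi$ induces isomorphisms $\phi_n:G_n\to G'_n$ for large $n$. By (D1), they match the images of the cusp subgroups.

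Let $\psi:G\to G'$ be given by (D2). In each finite quotient of $\wh G'$, the maps $\Phi$ and $\wh\psi$ are conjugate. By compactness, they are conjugate in $\wh G'$. \qed

\section{Faithfulness of the functors $J^H$}\label{sec:JH}

In this section, we first treat knot exteriors, and we then reduce all bottom tangles to that case.

\subsection{Review of profinite JSJ decompositions}

We use the following results.

\begin{itemize}
\item[(W1)] For a closed irreducible $3$-manifold with a hyperbolic JSJ piece, the profinite completion of the group acts on a profinite Bass--Serre tree. The stabilizers are the completions of the groups of the JSJ pieces and tori \cite{WZ1}. Every isomorphism between two such completions induces an equivariant isomorphism of the trees \cite{WZ3}.
\item[(W2)] For a cusped hyperbolic $3$-manifold, the closures of the cusp subgroups form a malnormal family in the profinite completion \cite{WZ2}.
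\item[(W3)] For such a manifold and a cusp subgroup $P$, every double coset $PgP$ is closed in the profinite topology \cite{HWZ}.
\end{itemize}

\subsection{Knot exteriors}

The \emph{root piece} of a knot exterior is the JSJ piece containing the boundary.

\begin{proposition}\label{prop:knot}
Let $X,X'$ be exteriors of non-trivial knots in $S^3$, bordered by a torus $\Sigma$ so that their meridians agree. Let $\Phi:\wh G_X\to\wh G_{X'}$ be an isomorphism under $\pi$. Then there is an isomorphism $f:X\to X'$ of bordered manifolds.

Moreover, $\Phi$ restricts to an isomorphism between the completed groups of the root pieces. If these pieces are hyperbolic, we can choose $f$ to induce this restriction up to conjugation.
\end{proposition}

\begin{proof}
Glue the exterior of a fixed hyperbolic knot to both $X$ and $X'$, extend $\Phi$ by the identity, and apply (W1). The isomorphism of trees fixes the vertex of the new piece. By (W2), it also fixes the edge of $\Sigma$. So we get an isomorphism between the rooted JSJ trees of $X$ and $X'$. For corresponding pieces and corresponding tori, we get compatible isomorphisms
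$$
\Phi_N:\wh G_N\to\wh G_{N'},\qquad\Phi_T:H_1(T;\wh\Z)\to H_1(T';\wh\Z).
$$
For the root piece, $\Phi_N$ is the restriction of $\Phi$.

Each torus $T$ splits $S^3$ into a solid torus and a knot exterior. The kernels of the maps from $H_1(T)$ to the homology of the two sides are generated by a meridian $m$ and a longitude $l$. The homology of each side is computed from that of the pieces by the Mayer--Vietoris sequence. Hence
\begin{equation}\label{eq:diag}
\Phi_T(m)=\mu\, m',\qquad\Phi_T(l)=\nu\, l'\qquad\text{for some }\mu,\nu\in\wh\Z^\times .
\end{equation}

Let $N$ be a piece with boundary tori $T_0,\dots,T_r$, where $T_0$ is the one nearest to $\Sigma$. Assume that $\Phi_{T_0}$ is induced by a homeomorphism. We claim that some homeomorphism $N\to N'$ induces all the $\Phi_{T_i}$. The proposition follows from this claim by induction from the root, since homeomorphisms of tori are determined up to isotopy by their action on homology.

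The piece $N$ is hyperbolic, or a torus knot exterior ($r=0$), or a cable space ($r=1$), or a composing space ($r\ge2$) \cite[Lemma VI.3.4]{JS}. In the first case, $\wh G_N$ has trivial center by (W2). In the other cases, the quotient of $\wh G_N$ by the closure of the fiber subgroup is a non-trivial free profinite product of procyclic groups. Such a product has trivial center \cite{RZ}, so the closure of the fiber subgroup is the center of $\wh G_N$. Thus $N$ and $N'$ are of the same type. We choose signs so that $\Phi_{T_0}$ maps $(m_0,l_0)$ to $(m'_0,l'_0)$.

\emph{Hyperbolic pieces.} By Theorem \ref{thm:cusp} and Mostow--Prasad rigidity, a homeomorphism $N\to N'$ induces $\Phi_N$ up to conjugation. By (W2), it maps each $T_i$ to $T_i'$ and induces $\Phi_{T_i}$.

\emph{Torus knot exteriors.} For the $(p,q)$ torus knot, the fiber is $pq\,m_0+l_0$. Hence $pq=p'q'$. The quotient by the center has maximal finite subgroups of orders $|p|$ and $|q|$ \cite{RZ}, so $\{|p|,|q|\}=\{|p'|,|q'|\}$. Since torus knots are invertible, these data determine $(N,m_0,l_0)$.

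\emph{Cable spaces.} We choose the signs of $m_1,l_1$ so that $m_1=pm_0$ and $l_0=pl_1$ in $H_1(N)=\Z m_0\oplus\Z l_1$, where $p\ge2$. We do the same for $N'$. Then \eqref{eq:diag} gives $p=\mu p'$ and $p'=\nu p$. Hence $p=p'$ and $\mu=\nu=1$. The fiber is $pq\,m_0+l_0$, so $q=q'$. Thus $N$ and $N'$ are the same cable space, with the same boundary bases.

\emph{Composing spaces.} Here $N$ is the product of a planar surface with a circle. For suitable signs, $H_1(N)$ has the basis $m_0,l_1,\dots,l_r$, and we have $m_i=m_0$ and $l_0=l_1+\dots+l_r$. So \eqref{eq:diag} holds with $\mu=\nu=1$ on each $T_i$, and a product homeomorphism has the required property.
\end{proof}

\subsection{Submanifolds of the sphere}

\begin{theorem}\label{thm:S3}
Let $X,Y$ be bordered manifolds such that $X$ embeds in $S^3$. If $n_X=n_Y$, then $X$ and $Y$ are isomorphic.
\end{theorem}

\begin{proof}
By Fox's theorem \cite{Fox}, there is a handlebody $C$ with $X\cup_\Sigma C\cong S^3$. Since $n_X=n_Y$, the group of $Y\cup_\Sigma C$ has no non-trivial finite quotient. Hence $Y\cup_\Sigma C\cong S^3$ as well. We argue by induction on the genus of $\Sigma$. In genus $0$, both manifolds are balls.

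By Lemma \ref{lem:count} and residual finiteness, the maps $\pi\to G_X$ and $\pi\to G_Y$ have the same kernel. By Dehn's lemma, the same simple closed curves bound disks in $X$ and in $Y$.

Suppose that an essential curve bounds such disks, and cut along them. If the curve is non-separating, we get bordered manifolds $X_1,Y_1$ with $G_X=G_{X_1}*\Z$ and $G_Y=G_{Y_1}*\Z$. Hence $n_{X_1}=n_{Y_1}$. If the curve is separating, then so are the disks, because closed surfaces in $S^3$ separate. We get boundary connected sums $X=X_1\natural X_2$ and $Y=Y_1\natural Y_2$, and
$$
n_X(Q,\sigma_1*\sigma_2)=n_{X_1}(Q,\sigma_1)\,n_{X_2}(Q,\sigma_2).
$$
For a bordered submanifold of $S^3$, the boundary group normally generates the fundamental group. So the trivial $\sigma$ has exactly one extension, and we deduce $n_{X_i}=n_{Y_i}$ for $i=1,2$. In both cases we conclude by induction.

Now suppose that $\Sigma$ is incompressible in $X$ and $Y$. In genus $1$, we apply Lemma \ref{lem:count} and Proposition \ref{prop:knot}.

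In higher genus, a theorem of Myers \cite{Mye} provides a knot in $C$ whose exterior $W$ is irreducible, boundary-irreducible, atoroidal and anannular. Then $X\cup W$ and $Y\cup W$ are exteriors of non-trivial knots in $S^3$, with the same meridian. Their JSJ tori can be isotoped off $W$. So their root pieces $N,N'$ contain $W$, and they are hyperbolic since they contain the closed incompressible surface $\Sigma$. By Lemma \ref{lem:count}, there is an isomorphism $\Phi$ between the completed knot groups which is the identity on $G_W$.

Let $f:X\cup W\to Y\cup W$ be given by Proposition \ref{prop:knot}. Take the base point on the boundary torus, and let $P$ be the group of this torus. On $G_N$ we have $\Phi=c\,f_*(\cdot)\,c^{-1}$ for some $c\in\wh G_{N'}$. Both $\Phi$ and $f_*$ are the identity on $P$, so $c\in\ol P$ by (W2). Choose $w\in G_W\setminus P$. Then $w=c\,f_*(w)\,c^{-1}$. By (W3), we can write $w=s\,f_*(w)\,t$ with $s,t\in P$. Therefore
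$$
s^{-1}c\ \in\ \ol P\cap f_*(w)\,\ol P\,f_*(w)^{-1}=\{1\},
$$
where we use (W2) and the fact that $P$ is closed in $G_{N'}$. So $c\in P$, and $f|_W$ is homotopic to the inclusion.

Homotopic closed incompressible surfaces are isotopic \cite[Corollary 5.5]{Wal}. After an isotopy we thus have $f(\Sigma)=\Sigma$, and hence $f(W)=W$ and $f(X)=Y$. The subgroup $G_W$ is its own normalizer in $G_Y*_\pi G_W$, since it fixes a unique vertex of the Bass--Serre tree. So $f|_W$ induces an inner automorphism of $G_W$. By \cite[Theorem 7.1]{Wal}, $f|_W$ is isotopic to the identity. Therefore $f|_X$ is isotopic to an isomorphism $X\to Y$ of bordered manifolds.
\end{proof}

\subsection{Proofs of Theorem \ref{thmA} and Corollary \ref{corA}}\label{sec:end}

The exterior of a bottom tangle embeds in $S^3$. So the first assertion of Theorem \ref{thmA} follows from Lemma \ref{lem:double} and Theorem \ref{thm:S3}.

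The isomorphism classes of pairs $(Q,\sigma)$ form a monoid under direct product, and each $n_X$ is a character of this monoid. By Theorem \ref{thm:S3}, distinct bottom tangles give distinct characters, which are therefore linearly independent. By Lemma \ref{lem:double}, no non-zero element of $\C\B(m,n)$ is killed by all the $J^{D(Q)}$. This proves the second assertion.

Finally, let $K$ be a $0$-framed oriented knot, with exterior $X$ bordered by the meridian and the longitude. Its Reshetikhin--Turaev invariants for $D(Q)$ are the values of the irreducible characters on the universal invariant. These characters span the conjugation-invariant functions on commuting pairs in $Q$. Since $n_X(Q,\cdot)$ is such a function, the invariants determine $n_X$. By Theorem \ref{thm:S3}, they determine the bordered manifold $X$, and hence $K$. \qed

\section{Perspectives}\label{sec:persp}

Theorem \ref{thmB} uses only the tree part of the LMO functor, which is invariant under homology cobordism. To remove the hypothesis of residual nilpotence, one must therefore use diagrams with loops.

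By Theorem \ref{thm:S3}, the faithfulness of $Z^\B$ is now equivalent to a comparison between the two forms of quantum invariants: it holds if and only if $Z^\B(T)$ determines the numbers $n_{E_T}(Q,\sigma)$ for all finite groups $Q$. Lemma \ref{lem:LMO} gives this when $Q$ is nilpotent. For other finite groups, we do not know whether it is true.

\end{document}
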